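\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\q}{\mathfrak q}
\newcommand{\ga}{\Gamma_K}
\newcommand{\gta}{\Gamma_K^{ta}}
\newcommand{\Ec}{\mathcal E^{\mathrm{cyc}}}
\newcommand{\El}{\mathcal E^{\mathrm{loc}}}
\newcommand{\Eg}{\mathcal E^{\mathrm{gl}}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Definition}{Definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

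\begin{document}

\title{Massey products over number fields are decided by four diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any number field and $p$ any prime. We show that $n$ mod $p$ characters of the
absolute Galois group of $K$ lift to a unipotent representation as soon as its first four
superdiagonals can be filled in. Three are enough, except exactly when $p=2$, $n\geq 10$
and $K$ embeds in $\Q_2$. For the tame Galois group three are always enough, so every
defined Massey product of characters vanishes in that group. We make the remaining
obstruction explicit, and we find all $(K,p,n)$ for which either group has the strong
$n$-fold Massey property.
\end{abstract}

\maketitle

Let $K$ be a number field and $p$ a prime number. We write $\ga$ for the absolute Galois
group of $K$, $\gta$ for the Galois group of its maximal tamely ramified extension, and
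$\zeta_m$ for a primitive $m$th root of unity. Maire, Min\'a\v c, Ramakrishna and T\^an
\cite{MMRT} found which Massey products of mod $p$ characters vanish in these two groups
when $\zeta_p\notin K$. We study the same question with no hypothesis on $K$ or $p$.

\medskip

For $n\geq 3$, let $U=U_{n+1}$ be the group of unipotent upper triangular matrices of size
$n+1$ over $\F_p$. Let $U^k$ be the normal subgroup on which the first $k$ superdiagonals
are zero, and let $\varphi:U\to U/U^1=\F_p^n$ be the projection. Given a profinite group
$\Gamma$ and $\chi_1,\dots,\chi_n\in H^1(\Gamma,\F_p)$, put
$$\theta:=(\chi_1,\dots,\chi_n):\Gamma\longrightarrow \F_p^n .$$

\begin{Definition}
A \emph{lift} of $\theta$ is a continuous homomorphism $\Gamma\to U$ inducing $\theta$. A
\emph{$k$-lift} is a continuous homomorphism $\Gamma\to U/U^k$ inducing $\theta$. We denote
by $D_n^k$ the set of those $\theta$ which have a $k$-lift.
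\end{Definition}

The sets $A_n$, $B_n$, $C_n$ of \cite{MMRT} are members of the chain
$$A_n=D_n^n\ \subset\ B_n=D_n^{n-1}\ \subset\ \cdots\ \subset\ C_n=D_n^2 .$$
By Dwyer's theorem \cite{Dw}, the Massey product of $\chi_1,\dots,\chi_n$ vanishes if and
only if $\theta\in A_n$, and is defined if and only if $\theta\in B_n$. The set $C_n$ is
given by the conditions $\chi_i\cup\chi_{i+1}=0$. One says that $\Gamma$ has the
\emph{strong $n$-fold Massey property} if $A_n=C_n$.

\medskip

For $n=3$ this property holds for the absolute Galois group of every field; see
\cite{HoWi} for the first case and \cite{EM}, \cite{MT} in general. Harpaz and Wittenberg
\cite{HW} proved that $A_n=B_n$ for $\ga$, so that $n-1$ diagonals decide whether $\theta$
lifts. The main theorem of \cite{MMRT} states that if $\zeta_p\notin K$, then $A_n=C_n$ for
both $\ga$ and $\gta$, so that two diagonals decide. It has since been followed by work on
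restricted ramification \cite{HLM} and on formality \cite{PQ}.

Less was known when $\zeta_p\in K$, a case which includes every $K$ if $p=2$. For $p=2$ and
$n=4$, a linearly independent tuple in $C_4$ lifts to $U$ \cite[Theorem 6.2]{GMT}. On the
other hand, an example of Harpaz and Wittenberg \cite[Example A.15]{GMT}, generalized by
Merkurjev and Scavia \cite[\S 5]{MS}, shows that $A_4\neq C_4$ over $\Q$. Guillot and
Min\'a\v c \cite{GM} raised the case of $n=4$ and odd $p$.

\medskip

Our main result is that the number of diagonals needed has an absolute bound, and that the
best bound is four.

\begin{Theorem}\label{main}
Let $K$ be a number field, $p$ a prime number and $n\geq 3$.
\begin{enumerate}
\item[$(i)$] For $\ga$ one has $A_n=D_n^4$. Moreover $A_n\neq D_n^3$ if and only if $p=2$,
$n\geq 10$ and $K$ embeds in $\Q_2$.
\item[$(ii)$] For $\gta$ one has $A_n=B_n=D_n^3$. A tuple of characters of $\gta$ has a lift
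on $\gta$ as soon as it has a $3$-lift on $\ga$.
\end{enumerate}
\end{Theorem}

The set $D_n^3$ can be described by linear algebra and sums of local invariants. Suppose
that $\zeta_p\in K$ and identify $\mu_p$ with $\F_p$. For a place $v$, let $\Gamma_v$ be a
decomposition group and $\inv_v:H^2(\Gamma_v,\F_p)\to\F_p$ the invariant. To
$e\in\F_p^{n-2}$ we attach the following linear system in the unknown $t\in\F_p^{n-2}$:
\begin{equation}\label{sys}
(t_i-e_i)\,\chi_{i+2}=t_{i-1}\,\chi_{i-1}\qquad (1\leq i\leq n-1).
\end{equation}
Here and below, a term whose index is out of range is zero.

\begin{Theorem}\label{crit}
Suppose that $\zeta_p\in K$, take $\Gamma=\ga$ or $\gta$, and let $\theta\in C_n$. Choose
cochains $c_i$ with $dc_i=-\chi_i\cup\chi_{i+1}$. If \eqref{sys} has a solution
$(t_{i,v})_i$ on every $\Gamma_v$, set
$$R(e):=\sum_v\sum_{i=1}^{n-2}t_{i,v}\,\inv_v(\chi_i\cup c_{i+1}+c_i\cup\chi_{i+2})\in\F_p.$$
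Then $R(e)$ is independent of the choices, and $\theta\in D_n^3$ if and only if $R(e)=0$
for all such $e$.
\end{Theorem}

From this we deduce the exact range of the strong Massey property. Together with
Theorem~\ref{main}, it tells us whether $A_n=D_n^k$ for every $K$, $p$, $n$ and $k\geq 2$,
in both groups.

\begin{Theorem}\label{range}
Each of $\ga$ and $\gta$ has the strong $n$-fold Massey property relative to $p$ if and only
if $n\leq N(K,p)$, where
$$N(K,p)=\begin{cases}
\infty&\text{if $\zeta_p\notin K$, or if $p=2$ and $\zeta_8\in K$,}\\
5&\text{if $p\geq5$ and $\zeta_p\in K$, or if $p=3$ and $\zeta_9\in K$,}\\
4&\text{if $p=3$, $\zeta_3\in K$ and $\zeta_9\notin K$,}\\
3&\text{if $p=2$ and $\zeta_8\notin K$.}
\end{cases}$$
\end{Theorem}

Every failure is caused by a linear relation among nearby characters.

\begin{Theorem}\label{generic}
Let $K$ and $p$ be arbitrary, take $\Gamma=\ga$ or $\gta$, and let $\theta\in C_n$ with
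$n\geq4$. If $p$ is odd, suppose that $\chi_i$ and $\chi_j$ are linearly independent for
$0<j-i\leq2$. If $p=2$, suppose that any four consecutive $\chi_i$ are linearly
independent. Then $\theta\in A_n$.
\end{Theorem}

In particular, $n$ independent characters come from a $U_{n+1}$-extension of $K$ exactly
when their consecutive cup products vanish, and the extension can be taken tame if the
characters are.

\medskip

We keep from \cite{MMRT} the point of view of \emph{local plans}, that is, of local lifts
prescribed in advance. When $\zeta_p\in K$ these cannot be prescribed freely. Our main
external tool is the theorem of Harpaz and Wittenberg \cite{HW0} on homogeneous spaces,
applied as in \cite{HW} to the splitting variety of P\'al and Schlank \cite{PS}. The
unramified Brauer group of this variety is computed in \cite{HW} for small $n$. We control
it for all $n$, and so find all the reciprocity laws that local plans must obey
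(Theorem~\ref{global}). They involve only the second superdiagonal. We then show that what a
local $3$-lift contributes to these laws can be matched by a local plan
(Proposition~\ref{local}), apart from one quadratic condition which occurs only over $\Q_2$.
Unlike the construction of \cite{MMRT}, ours gives no bound on the new ramified primes.

\medskip

If $\zeta_p\notin K$, then Theorems \ref{main}, \ref{range} and \ref{generic} follow from
\cite[Theorem 1]{MMRT} and Remark~\ref{reduc}(b). Outside that remark \emph{we assume from
now on that $\zeta_p\in K$ and $\theta\in C_n$}. We write $H^i(G)$ for $H^i(G,\F_p)$. Angle
brackets denote linear spans, and $ab$ is the pointwise product of two functions. Thus
$d(ab)=-a\cup b-b\cup a$ for characters $a$ and $b$. By \emph{reciprocity} we mean that the
local invariants of a class in $\Br(K)$ have sum zero.

\section{Tools for the lifting problem}

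\subsection{Diagonals}\label{diag}

Cochains $\rho_{i,j}$ with $\rho_{i,i+1}=\chi_i$ are the entries of a lift if and only if
$$d\rho_{i,j}=-o_{i,j},\qquad\text{where }\ o_{i,j}:=\sum_{i<l<j}\rho_{i,l}\cup\rho_{l,j}.$$
If this equation holds for the proper subintervals of $[i,j]$, then $o_{i,j}$ is a cocycle.

A \emph{diagonal} is a tuple of cochains $c=(c_1,\dots,c_{n-1})$ with
$dc_i=-\chi_i\cup\chi_{i+1}$. The diagonal of a lift is $(\rho_{i,i+2})_i$. Two diagonals
differ by a tuple of characters. Put
$$\kappa_i=\kappa_i(c):=\chi_i\cup c_{i+1}+c_i\cup\chi_{i+2}\qquad(1\leq i\leq n-2).$$
We call $c$ \emph{admissible} if all the $\kappa_i$ are coboundaries, that is, if $c$ comes
from a $3$-lift. For $t\in\F_p^{n-2}$ put $(\partial t)_i:=t_i\chi_{i+2}-t_{i-1}\chi_{i-1}$,
so that \eqref{sys} reads $\partial t=(e_i\chi_{i+2})_i$. For a tuple $x$ of characters we
have, in $H^2$,
\begin{equation}\label{adj}
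\sum_i t_i\bigl(\kappa_i(c+x)-\kappa_i(c)\bigr)=\sum_i x_i\cup(\partial t)_i .
\end{equation}

Let $c$ be admissible on $\Gamma_v$, and let $L_v$ be the space of
$x\in H^1(\Gamma_v)^{n-1}$ such that $c+x$ is admissible. It does not depend on $c$. By
\eqref{adj} and local duality, its orthogonal is the set of all $\partial t$. Hence, if we
put
$$[x,e]_v:=\sum_i e_i\inv_v(x_i\cup\chi_{i+2})$$
and call $e$ \emph{soluble} on a subgroup when \eqref{sys} has a solution there, then
\begin{equation}\label{sol}
e\text{ is soluble on }\Gamma_v\iff [x,e]_v=0\text{ for all }x\in L_v .
\end{equation}

\begin{rema}\label{reduc}
(a) The indices $i$ with $\chi_i=0$ cut $\theta$ into shorter tuples. A $k$-lift of $\theta$
restricts to $k$-lifts of these, and lifts of these give a block diagonal lift of $\theta$.
So to construct lifts we may assume that no $\chi_i$ is zero. Likewise, appending zeros to a
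counterexample gives counterexamples of all greater lengths.

(b) A homomorphism from $\ga$ to a $p$-group factors through $\gta$ exactly when it is
unramified above $p$. The map $H^1(\ga)\to\prod_{v|p}H^1(\Gamma_v)$ is onto, for any $K$, by
the Grunwald--Wang theorem. So a $2$-lift on $\ga$ of a tame $\theta$ can be made tame by
adding characters to the $c_i$. Thus for tame $\theta$ the condition $\theta\in C_n$ is the
same in both groups. This also deals with the blocks of length $2$ in (a).
\end{rema}

\subsection{The linear system}

Let $\Eg$, $\El$ and $\Ec$ be the spaces of those $e$ which are soluble, respectively, on
$\ga$, on every $\Gamma_v$, and on every procyclic subgroup of $\ga$. By Chebotarev's
theorem,
$$\Eg\subset\El\subset\Ec .$$
Let $S_0$ be the finite set of places at which $\theta(\Gamma_v)$ is not cyclic. Every
$e\in\Ec$ is soluble on $\Gamma_v$ for $v\notin S_0$. Consider the functions
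$$m_i:=\chi_i\chi_{i+1}\chi_{i+2},\qquad P_j=P_j(e):=\sum_{i\leq j}e_im_i .$$
Multiplying \eqref{sys} by $\chi_i\chi_{i+1}$ and summing, we find that wherever $t$ is a
solution,
\begin{equation}\label{tele}
P_j=t_jm_j=(t_{j+1}-e_{j+1})m_{j+1}.
\end{equation}

\begin{lemm}\label{system}
\begin{enumerate}
\item[$(i)$] Let $y\in H^1(\ga)^{n-1}$. Suppose that for each $\sigma\in\ga$ there is a $t$
with $y(\sigma)=(\partial t)(\sigma)$. Then $y=\partial t+(e_i\chi_{i+2})_i$ for some
$t\in\F_p^{n-2}$ and $e\in\Ec$.
\item[$(ii)$] If $e\in\Ec$ and $e_i\neq0$, then $\chi_i$ or $\chi_{i+2}$ lies in
$\langle\chi_{i-1},\chi_{i+3}\rangle$.
\item[$(iii)$] If $e\in\Ec$, then $P_j$ vanishes on the kernel of each of
$\chi_j,\dots,\chi_{j+3}$. In particular $P_{n-2}=0$.
\item[$(iv)$] Let $e\in\Ec$, and let $0=j_0<\dots<j_r=n-2$ be the indices with $P_j=0$. Put
$W_l:=\langle\chi_i,\chi_{i+1},\chi_{i+2}\rangle$, where $i=j_{l-1}+1$. Then
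$\chi_j\in W_l$ for $j_{l-1}<j\leq j_l+2$.
\item[$(v)$] If $t$ solves \eqref{sys} on $\Gamma_v$ and $(e_i,t_i)\neq(0,0)$, then
$\chi_i\cup\chi_{i+2}=0$ in $H^2(\Gamma_v)$.
\end{enumerate}
\end{lemm}

\begin{proof}
$(i)$ The character $y_i$ vanishes on $\ker\chi_{i-1}\cap\ker\chi_{i+2}$, so
$y_i=\alpha_i\chi_{i+2}-t_{i-1}\chi_{i-1}$ for some scalars. Take $e_i=\alpha_i-t_i$.

$(ii)$ At an element of $\ker\chi_{i-1}\cap\ker\chi_{i+3}$, equations $i$ and $i+1$ read
$(t_i-e_i)\chi_{i+2}=t_i\chi_i=0$. So $\chi_i\chi_{i+2}$ vanishes on this group, and a group
is not the union of two proper subgroups.

$(iii)$ This follows from \eqref{tele}.

$(iv)$ Let $j_{l-1}<j<j_l$ and suppose the claim known up to $\chi_{j+2}$. Then $P_j$ is a
nonzero function on the quotient of $\ga$ dual to $W_l$. If $\chi_{j+3}\notin W_l$, then
$\ker\chi_{j+3}$ maps onto this quotient, contradicting $(iii)$.

$(v)$ If $t_i\neq0$, then $\chi_i\in\langle\chi_{i+3}\rangle$ on $\Gamma_v$. If
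$t_i\neq e_i$, then $\chi_{i+2}\in\langle\chi_{i-1}\rangle$ on $\Gamma_v$. In both cases we
conclude by $\theta\in C_n$.
\end{proof}

\subsection{Local plans}\label{plans}

A \emph{local plan} at $v$ is a lift of $\theta|_{\Gamma_v}$. In this subsection all
characters are restricted to $\Gamma_v$. We write $a\perp b$ if $a\cup b=0$ in
$H^2(\Gamma_v)$. The pairing is perfect: if $a\notin\langle b,b'\rangle$, there is a
character $x\perp b,b'$ with $a\cup x$ arbitrary.

Local plans always exist, by the following known argument (see \cite[Proposition 4.1]{MT2}
and \cite[Theorem 3.5]{PSz}). We may assume that no $\chi_i$ is zero. Fill in the columns
from left to right, each from the bottom up. If the class of $o_{i,j}$ is not zero, then
$j-i\geq3$, and we kill it by adding a character to $\rho_{i+1,j}$. We need a version which
keeps track of the diagonal, and there the zero characters are the difficulty.

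Let $v$ be finite. The dimension $d_v$ of $H^1(\Gamma_v)$ is $2$ if $v\nmid p$ and
$2+[K_v:\Q_p]$ otherwise. So $d_v=3$ exactly when $p=2$ and $K_v=\Q_2$. Let $c$ be
admissible on $\Gamma_v$ and suppose that $\chi_k=0$, with $1\leq k\leq n$. Then $c_{k-1}$
and $c_k$ are characters, and the conditions on $\kappa_{k-2},\kappa_{k-1},\kappa_k$ are
\begin{equation}\label{zero}
\chi_{k-2}\perp c_{k-1},\qquad
\lambda_k:=\chi_{k-1}\cup c_k=-c_{k-1}\cup\chi_{k+1},\qquad c_k\perp\chi_{k+2}.
\end{equation}
To \emph{erase} $k$ is to replace $c_{k-1}$ and $c_k$ by $0$. The resulting diagonal $c'$ is
admissible, and
\begin{equation}\label{erase}
[c'-c,e]_v=e_{k-1}\inv_v\lambda_k .
\end{equation}

\begin{Definition}
An index $k$ is a \emph{link} of $c$ if $\chi_k=0$, $\lambda_k\neq0$,
$\chi_{k-1}\perp\chi_{k+1}$, and $\chi_{k-2},\chi_{k+2}$ are not both zero. The admissible
diagonal $c$ is \emph{bad} if $d_v=3$ and it has two links $k$ and $k+3$. Otherwise it is
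\emph{good}.
\end{Definition}

At a link, $\chi_{k\pm1}\neq0$. The characters $c_k$ and $\chi_{k+1}$ are independent,
because only the second is orthogonal to $\chi_{k-1}$, and both are orthogonal to
$\chi_{k+2}$. Likewise $c_{k-1}$ and $\chi_{k-1}$ are independent and orthogonal to
$\chi_{k-2}$. Hence links occur only if $d_v\geq3$.

\begin{lemm}\label{bad}
A bad diagonal does not come from a $4$-lift.
\end{lemm}

\begin{proof}
Write $(\chi_{k-1},\dots,\chi_{k+4})=(a,0,b,w,0,s)$. By \eqref{zero},
$c_k\in w^\perp\smallsetminus a^\perp$ and $c_{k+2}\in b^\perp\smallsetminus s^\perp$. So
$a\neq w$ and $b\neq s$. As $d_v=3$, we get $w^\perp=\langle b,s\rangle$ and
$b^\perp=\langle a,w\rangle$. Therefore $c_{k+2}\in a+\langle w\rangle$, and
$o_{k,k+4}=c_k\cup c_{k+2}$ has the nonzero class $c_k\cup a$.
\end{proof}

\begin{prop}\label{local}
Let $v$ be finite and let $c$ be a good diagonal on $\Gamma_v$. There is a local plan whose
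diagonal $c'$ satisfies $[c'-c,e]_v=0$ for all $e\in\Ec$.
\end{prop}

\begin{proof}
Call a change $c_i\mapsto c_i+x$ \emph{harmless} if $x\perp\chi_{i-1},\chi_{i+2}$. It
preserves admissibility, the $\lambda_k$, and the pairing with every $e$.

\smallskip
$\bullet$ \emph{Reduction to the case where every zero is a link.}
Erase each zero $k$ which is not a link. By \eqref{erase} this matters only if
$\lambda_k\neq0$, so that $\chi_{k\pm1}\neq0$. If $\chi_{k-2}=\chi_{k+2}=0$, then
$e_{k-1}=0$ on $\Ec$ by Lemma~\ref{system}$(ii)$. Otherwise
$\chi_{k-1}\cup\chi_{k+1}\neq0$, and we can compensate at the end by conjugating the plan by
an elementary matrix $1+\alpha E_{k,k+1}$. Indeed this adds $-\alpha\chi_{k-1}$ to $c_{k-1}$
and $\alpha\chi_{k+1}$ to $c_k$, and so changes the pairing by
$-\alpha e_{k-1}\inv_v(\chi_{k-1}\cup\chi_{k+1})$. We cut $\theta$ at the erased indices and
take a block diagonal plan. It remains to show that if every zero of $\theta$ is a link,
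then $c$ comes from a lift after harmless changes.

\smallskip
$\bullet$ \emph{Links $k$ and $k+3$.} Here $d_v\geq4$, since $c$ is good. The harmless
changes of $c_k$ fill an affine space of dimension at least $2$ which avoids $0$. So we may
assume that $c_k\notin\langle\chi_{k+1},\chi_{k+4}\rangle$. A harmless change of $c_{k+2}$
then gives
\begin{equation}\label{three}
c_k\perp c_{k+2}.
\end{equation}

$\bullet$ \emph{Links $k$ and $k+2$.} Write $(\chi_{k-1},\dots,\chi_{k+3})=(a,0,b,0,s)$. By
the definition of a link, $\chi_{k-2}$ and $\chi_{k+4}$ are nonzero. We arrange that
\begin{equation}\label{two}
c_{k-1}\perp c_{k+1},\qquad c_k\perp c_{k+2},\qquad
c_k\notin\langle\chi_{k+1},\chi_{k+5}\rangle .
\end{equation}
The characters $a$ and $s$ are orthogonal to $b$, while $c_{k-1}$ and $c_{k+2}$ are not. So
$c_{k-1}\notin\langle s\rangle$, and a harmless change of $c_{k+1}$ gives the first
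condition. Also $c_{k+2}\notin\langle a\rangle$, so the harmless changes of $c_k$ which
satisfy the second condition fill an affine hyperplane of $c_{k+2}^\perp$ avoiding $0$. They
span $c_{k+2}^\perp$, which has dimension at least $2$ and does not contain $b$. Hence one
of them satisfies the third condition.

Distinct pairs of links in these two steps involve disjoint sets of entries $c_i$. So we may
assume \eqref{three} and \eqref{two} for all pairs at once.

\smallskip
$\bullet$ \emph{The columns.} We fill in the columns $j$ from left to right, each from the
bottom up, with $\rho_{i,i+2}=c_i$. On column $j$ we impose one more condition:
\begin{itemize}
\item[$(*)$] if $j\leq n$ and $k=j-3$ is a link, then the cocycle
$o_{k,k+4}=c_k\cup c_{k+2}+\rho_{k,j}\cup\chi_{k+3}$ is a coboundary.
\end{itemize}
The class of $o_{j-3,j}=\kappa_{j-3}$ is zero. Suppose that the class of $o_{i,j}$ is not
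zero, with $i\leq j-4$. If $\chi_i\neq0$, we repair this by adding a character to
$\rho_{i+1,j}$. If $i$ is a link, then $i\leq j-5$ by $(*)$ for column $j-1$. We then add to
$\rho_{i+2,j}$ a character $x\perp\chi_{i+1}$ and choose $\rho_{i+1,j}$ anew. This changes
$o_{i,j}$ by $c_i\cup x$, whose class is arbitrary because
$c_i\notin\langle\chi_{i+1}\rangle$. No repair alters $c$.

It remains to secure $(*)$. There are four cases.

$-$ If $\chi_{k+3}=0$, then $(*)$ is \eqref{three}.

$-$ If $\chi_{k+2}=0$, then $\kappa_k$ is the zero cochain and we take $\rho_{k,j}=0$. By
\eqref{two}, $o_{k-1,j}=c_{k-1}\cup c_{k+1}$ needs no repair, and $k-2$ is not a link. So
$\rho_{k,j}$ stays zero, and $(*)$ follows from \eqref{two}.

$-$ Suppose that $\chi_{k+2}\neq0$ and that $\chi_{k+3}$ is a nonzero multiple of
$\chi_{k-1}$. Then $\chi_{k+1}$ and $\chi_{k+4}$ are orthogonal to $\chi_{k-1}$, so
$c_k\notin\langle\chi_{k+1},\chi_{k+4}\rangle$. Once column $j$ is complete, a harmless
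change of $c_{k+2}$ gives $(*)$. This entry lies in column $j+1$. As
$\chi_{k+2},\chi_{k+3}\neq0$, it occurs in no instance of \eqref{three} or \eqref{two}.

$-$ Suppose that $\chi_{k+2}\neq0$ and $\chi_{k+3}\notin\langle\chi_{k-1}\rangle$. Choose
$\rho_{k,j}$ at the outset so that $(*)$ holds. It is altered only by the repair in row
$k-1$ and, if $k-2$ is a link, by the repair in row $k-2$. Both can be made with characters
orthogonal to $\chi_{k+3}$. For the first, $\chi_{k-1}\notin\langle\chi_{k+3}\rangle$. For
the second, $c_{k-2}\notin\langle\chi_{k-1},\chi_{k+3}\rangle$ by \eqref{two}.
\end{proof}

\subsection{Duality and auxiliary primes}

We use the following standard form of Poitou--Tate duality.

\begin{lemm}\label{PT}
Let $M$ be a finite $\ga$-module with Cartier dual $M'$. Let
$\Lambda_v\subset H^1(\Gamma_v,M)$ be subgroups, almost all containing the unramified
classes, and let $x_v\in H^1(\Gamma_v,M)$ be almost all zero. There is an $x\in H^1(\ga,M)$
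with $x-x_v\in\Lambda_v$ for all $v$ if and only if $\sum_v\inv_v(x_v\cup y)=0$ for every
$y\in H^1(\ga,M')$ orthogonal to all the $\Lambda_v$.
\end{lemm}

\begin{proof}
In the restricted product of the $H^1(\Gamma_v,M)$, the $\Lambda_v$ define an open subgroup.
Its sum with the image of $H^1(\ga,M)$ is open, hence closed. By \cite[(8.6.10)]{NSW}, the
annihilator of this sum consists of the images of the classes $y$ of the statement.
\end{proof}

The next two lemmas are needed only for the counterexamples. In both, $S$ is a finite set of
places containing those above $p$ and $\infty$.

\begin{lemm}\label{char}
Let $L/K$ be finite Galois with group $G$ and unramified outside $S$. Let $\gamma\in G$, and
let $\psi_v\in H^1(\Gamma_v)$ for $v\in S$. Suppose that
$\eta(\gamma)=\sum_{v\in S}\inv_v(\psi_v\cup\eta)=0$ for all $\eta\in H^1(G)$. Then there is
a $\psi\in H^1(\ga)$ which restricts to the $\psi_v$ and is ramified at exactly one prime
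$\q\notin S$, and $\q$ can be taken with Frobenius $\gamma$ in $G$.
\end{lemm}

\begin{proof}
Let $F$ be the maximal elementary abelian $p$-extension of $K$ unramified outside $S$. On
the characters of $\Gal(F/K)$, the form $\eta\mapsto-\sum_{v\in S}\inv_v(\psi_v\cup\eta)$ is
evaluation at some $\gamma'$. Both $\gamma$ and $\gamma'$ are trivial on $L\cap F$, so some
$\q\notin S$ has Frobenius $(\gamma,\gamma')$ in $LF$. Take a ramified $\psi_\q$ such that
$\inv_\q(\psi_\q\cup\eta)$ is the value of $\eta$ at Frobenius for every unramified $\eta$.
Apply Lemma~\ref{PT}, with $\Lambda_v=0$ on $S$ and $\Lambda_v$ the unramified subgroup
elsewhere.
\end{proof}

\begin{lemm}\label{pair}
Let $p=2$ and $\zeta_8\notin K$. There are characters $\tilde a,\tilde s:\gta\to\Z/4$ and a
prime $\q$ such that:
\begin{enumerate}
\item[$(i)$] on $\Gamma_\q$, $\tilde a$ is unramified of order $2$ and $\tilde s\bmod 2$ is
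ramified;
\item[$(ii)$] at every other place, $\tilde s=0$, or $\tilde s=\tilde a$, or the place is
finite and both are unramified.
\end{enumerate}
If $\zeta_4\notin K$, then for any character $\tilde a$ of $\ga$ of order $4$ unramified
outside $S$, one can obtain $(i)$ with $\tilde s$ trivial on $S$ and ramified only at $\q$.
\end{lemm}

\begin{proof}
Suppose that $\zeta_4\notin K$. Tame characters of order $4$ exist, so it is enough to prove
the last assertion. Let $H\subset K^\times/K^{\times4}=H^1(\ga,\mu_4)$ be the finite group
of classes unramified outside $S$, and put $F=K(\zeta_4,\sqrt[4]{H})$. The elements of
$\Gal(F/K)$ which move $\zeta_4$ are involutions, and they generate. So $\tilde a$ is
nontrivial on $\Gamma_F$, and some $\q\notin S$ splits completely in $F$ and has
$\tilde a(\mathrm{Frob}_\q)=2$. Apply Lemma~\ref{PT} to $M=\Z/4$, with the same $\Lambda_v$
as above, $x_\q$ totally ramified of order $4$, and all other $x_v=0$.

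Suppose that $\zeta_4\in K$. Take an odd prime $\q_0$ inert in $K(\zeta_8)$, so that
$N(\q_0)\equiv5\pmod 8$. Take $\alpha\in K^\times$ of valuation $1$ at $\q_0$ which is a
fourth power above $2$. Let $S$ consist of the places above $2\infty$ and those where
$\alpha$ is not a unit. Every ray class contains primes. So there is a $\beta\in K^\times$
such that $\beta/\alpha$ is a fourth power at $\q_0$, $\beta$ is a fourth power at the rest
of $S$, and the divisor of $\beta$ outside $S$ is one prime $\q$. The quartic Hilbert symbol
$(\alpha,\beta)$ equals $(\alpha,-1)=-1$ at $\q_0$, hence also $-1$ at $\q$. Take for
$\tilde a,\tilde s$ the Kummer characters of $\alpha,\beta$.
\end{proof}

\section{Two global lifting results}

\subsection{The third diagonal}

We prove Theorem~\ref{crit} for $\ga$. The case of $\gta$ will then follow from the last
assertion of Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{crit}]
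Since local plans exist, there are $x_v\in H^1(\Gamma_v)^{n-1}$ such that $c+x_v$ is
admissible on $\Gamma_v$. The $\kappa_i(c)$ are locally trivial almost everywhere, so we can
take almost all $x_v$ zero. By \eqref{adj},
$$R(e)=-\sum_v[x_v,e]_v\qquad(e\in\El).$$
Thus $R(e)$ does not depend on the $t_{i,v}$. A change of $c$ changes the $x_v$ by a global
tuple, which by reciprocity does not affect the sum.

By the Hasse principle for $\Br(K)$, a diagonal $c+x$ is admissible if and only if
$x-x_v\in L_v$ for all $v$. Apply Lemma~\ref{PT} with $M=\F_p^{n-1}$ and $\Lambda_v=L_v$. By
\S\ref{diag}, the $y$ to be tested are those which are locally of the form $\partial t$
everywhere. By Chebotarev's theorem and Lemma~\ref{system}$(i)$, they are the tuples
$\partial t+(e_i\chi_{i+2})_i$ with $e\in\El$. The first term contributes $0$, by
\eqref{adj} and reciprocity. The second contributes $-R(e)$.
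\end{proof}

Note that $R$ vanishes on $\Eg$, by reciprocity.

\subsection{Tame inertia in $U^1$}

Put $M:=U^1/U^3$. This is the abelianization of $U^1$, and $\ga$ acts on it by conjugation
through $\theta$. It has as a basis the matrix units $E_{i,i+2}$ and $F_i:=E_{i,i+3}$. For
$g\in\F_p^n$, call $u\in U^1$ \emph{$g$-tame} if for every positive integer
$q\equiv1\pmod p$ there is an $s\in\varphi^{-1}(g)$ with $sus^{-1}=u^q$. Let $M(g)\subset M$
be the span of the $g$-tame elements. It is stable under conjugation by $U$.

\begin{lemm}\label{tame}
\begin{enumerate}
\item[$(i)$] If $g_ix_{i+1}=x_ig_{i+2}$ for $1\leq i\leq n-2$, then
$\sum x_iE_{i,i+2}\in M(g)$.
\item[$(ii)$] If at most one of $g_i,g_{i+1},g_{i+2}$ is zero, then $F_i\in M(g)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Grade $\F_p^{n+1}$ by giving the basis vectors degrees with
$\deg(i+1)-\deg(i)\in\{0,1\}$. Suppose that a matrix $T$ lowers the degree by exactly $2$
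and commutes with some $s_0\in\varphi^{-1}(g)$. We claim that $1+T$ is $g$-tame. Put
$T':=(1+T)^q-1\in T+T^2\F_p[T]$. Choose a homogeneous Jordan basis $\{T^kz\}$ for $T$, and
define $w$ by $w(T^kz)=T'^kz$. Then $wT=T'w$. Moreover $w-1$ lowers degrees by at least $2$,
so $w\in U^1$. The element $s=ws_0$ proves the claim.

Put $N:=\sum g_iE_{i,i+1}$. The claim with $\deg(i)=i$ and $s_0=1+N$ gives $(i)$.

For $(ii)$, let $[a,b]$ be a maximal interval on which the $g_i$ are nonzero. Apply $(i)$
with $x_i=g_ig_{i+1}$ for $a\leq i<b$ and $x_i=0$ otherwise. Conjugating by $1+E_{k,k+1}$,
we get
$$x_{k+1}F_k-x_{k-2}F_{k-2}\in M(g)\qquad(1\leq k\leq n).$$
Ascending induction gives $F_k\in M(g)$ whenever $x_{k+1}\neq0$, and descending induction
gives it whenever $x_k\neq0$. This settles the cases $g_{i+1}g_{i+2}\neq0$ and
$g_ig_{i+1}\neq0$.

There remains the case $g_ig_{i+2}\neq0$, $g_{i+1}=0$. Take $\deg(i+1)=\deg(i+2)$, with all
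other steps equal to $1$. Then $N':=N+E_{i,i+2}$ lowers the degree by $1$. The claim applies
to $s_0=1+N'$ and
$$T=N'^2=N^2+g_{i-1}F_{i-1}+g_{i+2}F_i .$$
The first two terms lie in $M(g)$ by what we have already shown. Hence so does $F_i$.
\end{proof}

\subsection{The local-global principle}

The following theorem replaces, for the group $U$ and $\zeta_p\in K$, the global lifting
result of \cite{MMRT}.

\begin{theo}\label{global}
Suppose that no $\chi_i$ is zero and that $c$ is an admissible diagonal on $\ga$. Let
$S\supset S_0$ be a finite set of places. For $v\in S$, let $\rho_v$ be a local plan, with
diagonal $c_v$. The following are equivalent:
\begin{enumerate}
\item[$(i)$] $\theta$ has a lift whose restriction to $\Gamma_v$ is $U^1$-conjugate to
$\rho_v$ for all $v\in S$;
\item[$(ii)$] $\sum_{v\in S}[c_v-c,e]_v=0$ for all $e\in\Ec$.
\end{enumerate}
\end{theo}

\begin{proof}
By \eqref{sol}, a local plan at $v\notin S_0$ contributes $0$ to such a sum. So $(i)$
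implies $(ii)$ by reciprocity. Assume $(ii)$, and choose arbitrary local plans $\rho_v$,
with diagonals $c_v$, at the places outside $S$.

\smallskip
$\bullet$ \emph{The splitting variety.} We recall the setting of \cite[\S2]{HW}. Embed $U$
in some $\SL_m$, let $T_\theta$ be the $\F_p^n$-torsor over $K$ given by $\theta$, and put
$V:=(\SL_m\times T_\theta)/U$. This is a homogeneous space of $\SL_m$ with geometric
stabilizer $U^1$. For a field $F\supset K$, the $\SL_m(F)$-orbits in $V(F)$ correspond to
the $U^1$-conjugacy classes of lifts of $\theta|_{\Gamma_F}$. These orbits are open when
$F=K_v$. The stabilizer is supersolvable as a group with outer Galois action. So, by
\cite[Th\'eor\`eme B]{HW0}, $V(K)$ is dense in the set of points of $\prod_vV(K_v)$
orthogonal to the unramified Brauer group $\Br_{\mathrm{nr}}(V)$. It therefore suffices to
prove that points corresponding to the $\rho_v$ are orthogonal to every
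$\mathcal A\in\Br_{\mathrm{nr}}(V)$.

Over $\overline K$ we have $V\simeq\SL_m/U^1$. The unramified Brauer group of this variety
is the Bogomolov multiplier of $U^1$ \cite{Bo}, which is zero by \cite[Theorem 3.1]{Mi}. So
$\mathcal A$ dies over $\overline K$.

Let $\bar\rho$ be a $3$-lift with diagonal $c$, and $T_{\bar\rho}$ the corresponding
$U/U^3$-torsor. Then $Z:=(\SL_m\times T_{\bar\rho})/U$ is an $M$-torsor over $V$. Over
$\overline K$ it is $\SL_m/U^3\to\SL_m/U^1$, so its type is an isomorphism from
$M'=\mathrm{Hom}(M,\F_p)$ to $\mathrm{Pic}(V_{\overline K})$. The invertible functions on
$V_{\overline K}$ are constant. By \cite[Theorem 4.1.1]{Sk}, it follows that
$\mathcal A=[Z]\cup\beta$ modulo $\Br(K)$, for some cocycle $\beta:\ga\to M'$. The fibre of
$Z$ at a point corresponding to a lift $\rho$ has class $[\rho\bar\rho^{-1}]$, up to a fixed
sign. So we must prove that
\begin{equation}\label{BM}
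\sum_v\inv_v\bigl([\rho_v\bar\rho^{-1}]\cup\beta\bigr)=0 .
\end{equation}

$\bullet$ \emph{The form $\beta(\sigma)$ kills $M(\theta(\sigma))$ for every
$\sigma\in\ga$.} As $\mathcal A$ is unramified, $[Z]\cup\beta$ vanishes on $V(K_v)$ for
almost all $v$. By Chebotarev's theorem we can choose such a $v\nmid p$ at which $\bar\rho$
and $\beta$ are unramified, with a Frobenius $\sigma_v$ at which $\theta$ and $\beta$ take
the same values as at $\sigma$. Let $u$ be $\theta(\sigma)$-tame, and take $s$ for $q=N(v)$.
Sending $\sigma_v$ to $s$ and a generator of tame inertia to $u$ defines a local plan
$\rho$. Since $\beta$ is unramified at $v$, the invariant of $[\rho\bar\rho^{-1}]\cup\beta$
is $\beta(\sigma)(u)$ times a nonzero constant. Hence $\beta(\sigma)(u)=0$.

\smallskip
$\bullet$ \emph{Conclusion.} The element $F_i$ is fixed by $\ga$, so
$\sigma\mapsto\beta(\sigma)(F_i)$ is a character. By Lemma~\ref{tame}$(ii)$ it vanishes on
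the set of $\sigma$ killed by at most one of $\chi_i,\chi_{i+1},\chi_{i+2}$. This set
generates $\ga$. Indeed, suppose that two of the three characters kill $\sigma$. As they are
nonzero, some $\tau$ is killed by neither, and then both $\tau$ and $\sigma\tau$ lie in the
set.

So $\beta$ kills all the $F_i$, and is given by the characters
$y_i(\sigma):=\beta(\sigma)(E_{i,i+2})$. For $g=\theta(\sigma)$, the vectors $x$ of
Lemma~\ref{tame}$(i)$ are those orthogonal to all $(\partial t)(\sigma)$. They are
orthogonal to $y(\sigma)$, so $y(\sigma)$ is of the form $(\partial t)(\sigma)$. By
Lemma~\ref{system}$(i)$, $y=\partial t+(e_i\chi_{i+2})_i$ with $e\in\Ec$. The image of
$[\rho_v\bar\rho^{-1}]$ in $H^1(\Gamma_v,U^1/U^2)$ is $c_v-c$. By \eqref{adj}, the left side
of \eqref{BM} is therefore $\sum_v[c_v-c,e]_v$, and this is $0$.
\end{proof}

\begin{coro}\label{good}
Suppose that no $\chi_i$ is zero and that $c$ is admissible on $\ga$. If there are good
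diagonals $c_v$ for $v\in S_0$ such that $\sum_{v\in S_0}[c_v-c,e]_v=0$ for all $e\in\Ec$,
then $\theta$ has a lift. If $\theta$ is tame, the lift can be taken tame.
\end{coro}

\begin{proof}
Combine Proposition~\ref{local} and Theorem~\ref{global}. If $\theta$ is tame, the places
above $p$ lie outside $S_0$. We add them to $S$ and give them unramified plans.
\end{proof}

\section{Applications}

\subsection{Three or four diagonals suffice}

\begin{proof}[Proof of Theorem~\ref{main}]
By Remark~\ref{reduc} we may assume that no $\chi_i$ is zero. Let $c$ be the diagonal of a
$3$-lift on $\ga$. If $c$ is good at every $v\in S_0$, then Corollary~\ref{good} applies
with $c_v=c$. This happens in each of the following cases:
\begin{itemize}
\item[$-$] $c$ comes from a $4$-lift, by Lemma~\ref{bad};
\item[$-$] $p$ is odd or $K$ does not embed in $\Q_2$, since then no $d_v$ equals $3$;
\item[$-$] $\theta$ is tame, since then $S_0$ contains no place above $p$.
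\end{itemize}
For $n\geq4$ we have $B_n\subset D_n^3$. For $n=3$, Lemma~\ref{system}$(ii)$ gives $\Ec=0$,
so every $\theta\in B_3$ has a $3$-lift on $\ga$ by Theorem~\ref{crit}. Hence $A_n=B_n$ for
$\gta$. It remains to compare $A_n$ with $D_n^3$ for $\ga$ when $p=2$ and $K$ embeds in
$\Q_2$. This is done in Propositions \ref{ten} and \ref{nine} below.
\end{proof}

\subsection{When the cup products suffice}

\begin{proof}[Proof of Theorem~\ref{generic}]
It is enough to show that $\Ec=\Eg$. Indeed, Theorem~\ref{crit} then gives a $3$-lift, and
by \eqref{sol} condition $(ii)$ of Theorem~\ref{global} holds for all choices of local
plans. Let $e\in\Ec$.

Let $p=2$. If $i$ is the least index with $e_i\neq0$, then $P_i=m_i\neq0$. By
Lemma~\ref{system}$(iv)$ we get $i<n-2$ and
$\chi_{i+3}\in\langle\chi_i,\chi_{i+1},\chi_{i+2}\rangle$, which is excluded. So $e=0$.

Let $p$ be odd. Suppose that $t_1,\dots,t_{i-1}$ solve the first $i-1$ equations of
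\eqref{sys} on $\ga$, so that $P_{i-1}=t_{i-1}m_{i-1}$. If $t_{i-1}=0$, take $t_i=e_i$.
Otherwise $m_{i-1}$ vanishes on $\ker\chi_{i+2}$. A vector space over $\F_p$ is not the
union of three proper subspaces. Hence $i\leq n-2$, and $\chi_{i+2}$ is proportional to one
of $\chi_{i-1},\chi_i,\chi_{i+1}$. By hypothesis it is the first, and we can solve for
$t_i$.
\end{proof}

The next two propositions, with Theorem~\ref{main}, give the positive part of
Theorem~\ref{range}. Both concern $\ga$.

\begin{prop}\label{small}
Let $p$ be odd. Then $C_4=D_4^3$. If $p\geq5$ or $\zeta_9\in K$, then $C_5=D_5^3$.
\end{prop}

\begin{proof}
We may assume that no $\chi_i$ is zero. Let $e\in\El$. For odd $p$, a cubic form which
vanishes as a function is zero. So for $n=4$, the equality $P_2=0$ gives
$e_1\chi_1+e_2\chi_4=0$, and $t=(e_1,0)$ is a solution on $\ga$.

Let $n=5$ and $e\notin\Eg$. The same argument shows that $e_1\neq0$ and $e_3\neq0$, and this
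stays true when we add an element of $\Eg$ to $e$. It follows that $\chi_1$ is not
proportional to $\chi_4$, nor $\chi_2$ to $\chi_5$. By Lemma~\ref{system}$(ii)$, the
characters $\chi_2,\chi_3,\chi_4$ are then proportional. Conjugation by diagonal matrices
rescales the $\chi_i$, so we may assume that $\theta=(b,a,a,a,b')$.

Take $c_2=c_3=a^2/2$. Where $a|_{\Gamma_v}=0$, all the $\kappa_i$ vanish. Elsewhere
$t_{1,v}=e_1$ and $t_{3,v}=0$. Reciprocity for $\kappa_1$ now gives
\begin{equation}\label{five}
R(e)=\sum_v t_{2,v}\inv_v\kappa_2,\qquad \kappa_2=\tfrac12(a\cup a^2+a^2\cup a).
\end{equation}
For $p\geq5$ we have $\kappa_2=-d(a^3/6)$. For $p=3$, the cocycle $\kappa_2$ is the pullback
by $a$ of a generator of $H^2(\Z/3)$. Its class is thus $\pm\,\omega\cup a$, where $\omega$
is the Kummer character of $\zeta_3$. This is zero if $\zeta_9\in K$.
\end{proof}

For $p=2$ we need a cochain identity. Put
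$$\hat m_i:=\chi_i\cup\chi_{i+1}\cup\chi_{i+2},\qquad
\eta_i(\sigma,\tau):=\chi_i(\sigma\tau)\chi_{i+1}(\sigma)\chi_{i+2}(\tau).$$
Expanding $(\chi_ic_{i+1})(\sigma\tau)$ gives
$d(\chi_ic_{i+1})=\chi_i\cup c_{i+1}+c_{i+1}\cup\chi_i+\eta_i$. Hence
$d\eta_i=\hat m_i+\chi_{i+1}\cup\chi_{i+2}\cup\chi_i$. If $t$ solves \eqref{sys} on
$\Gamma_v$, it also follows that, modulo coboundaries on $\Gamma_v$,
\begin{equation}\label{homot}
\sum_it_i\kappa_i\equiv\sum_ie_i\,c_i\cup\chi_{i+2}+\sum_it_i\eta_i .
\end{equation}

\begin{prop}
If $p=2$ and $\zeta_8\in K$, then $C_n=D_n^3$ for all $n$.
\end{prop}

\begin{proof}
We use cochains with values in $\mu_4\supset\mu_2=\F_2$, written additively. For a finite
space $W$ of characters, a \emph{$W$-cochain} is one inflated from the elementary abelian
group $G$ dual to $W$. We use two facts.

(a) A class in $H^3(G)=\mathrm{Sym}^3W$ which vanishes as a function is a sum of Bocksteins
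$x^2y+xy^2$. So it dies in $H^3(G,\mu_4)$.

(b) By the universal coefficient theorem, $H^2(G,\mu_4)$ is generated by cup products and by
classes whose images in the Brauer group are quaternion algebras $(x,\zeta_4)$. The latter
split, as $\zeta_8\in K$. So a $W$-cocycle of degree $2$ is a coboundary on $\Gamma_v$ if
all cup products on $W$ vanish at $v$.

Let $e\in\El$. Take $j_l$ and $W_l$ from Lemma~\ref{system}$(iv)$, and put
$I_l:=(j_{l-1},j_l]$. By (a), there are $W_l$-cochains $f_l$ with
$df_l=\sum_{i\in I_l}e_i\hat m_i$; we take $f_l=0$ if these $e_i$ are all zero. Then
$\Omega:=\sum_ie_i\,c_i\cup\chi_{i+2}-\sum_lf_l$ is a cocycle on $\ga$. We show that
$\sum_it_{i,v}\kappa_i$ is cohomologous to $\Omega$ on each $\Gamma_v$. Reciprocity then
gives $R(e)=0$.

Restrict everything to $\Gamma_v$. By \eqref{homot}, the difference is cohomologous to
$\sum_l\Phi_l$, where $\Phi_l:=f_l+\sum_{i\in I_l}t_i\eta_i$. Using \eqref{sys}, put
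$$\omega_j:=t_j\,\chi_{j+1}\cup\chi_{j+2}\cup\chi_j=(t_{j+1}+e_{j+1})\hat m_{j+1},
\qquad \omega_0=\omega_{n-2}=0 .$$
Then $d(t_i\eta_i)=e_i\hat m_i+\omega_{i-1}+\omega_i$, so that
$d\Phi_l=\omega_{j_{l-1}}+\omega_{j_l}$.

Let $j=j_l$. If $\omega_j=0$, put $\phi_l=0$. If not, then $\chi_j=\chi_{j+3}$ on
$\Gamma_v$, so $W:=\langle\chi_j,\chi_{j+1},\chi_{j+2}\rangle$ lies in the restrictions of
both $W_l$ and $W_{l+1}$. The function attached to $\omega_j$ is $t_jm_j=P_j=0$. So by (a),
$\omega_j=d\phi_l$ for a $W$-cochain $\phi_l$. Thus $\sum_l\Phi_l$ is the sum of the
$W_l$-cocycles $\Phi_l+\phi_l-\phi_{l-1}$.

Let $i=j_{l-1}+1$. If $e_i=t_i=0$, then $I_l=\{i\}$ and the $l$th cocycle is zero.
Otherwise all cup products on $W_l$ vanish at $v$, by Lemma~\ref{system}$(v)$ and because
$-1$ is a square. We conclude by (b).
\end{proof}

\subsection{When they do not}

We finish the proof of Theorem~\ref{range}. By Remark~\ref{reduc}, it is enough to find, for
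$n=N(K,p)+1$, a tame $\theta\in C_n$ with no $3$-lift on $\ga$. The first example is
detected by the splitting of a prime in a Heisenberg extension, that is, by a triple symbol
of the kind introduced by R\'edei (see \cite{KM}).

\begin{prop}
For odd $p$ there is a tame $\theta\in C_6\smallsetminus D_6^3$. If $p=3$ and
$\zeta_9\notin K$, there is a tame $\theta\in C_5\smallsetminus D_5^3$.
\end{prop}

\begin{proof}
$\bullet$ Take a tame character $s\neq0$. Lemma~\ref{char} gives a character $b$ which is
trivial above $p$ and where $s$ ramifies, and is ramified at just one prime, where $s$ is
trivial. Then $s,b$ are independent and $s\cup b=-df$ for a cochain $f$. The triple
$(s,b,f)$ cuts out a $U_3$-extension $L/K$. Let $S$ consist of the places above $p\infty$
and those ramified in $L$. Lemma~\ref{char} gives a character $a$, trivial on $S$ and
ramified at just one prime $\q$, whose Frobenius generates the centre of $\Gal(L/K)$. Then
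$$\theta:=(s,b,a,a,b,s)\in C_6 .$$
Suppose that $c$ is admissible. Then $x:=c_1-c_5-2f+sb$ is a character of $\ga$. Let $v$ be
a place where $a\neq0$. On $\Gamma_v$ we have $s=\lambda a$ for some $\lambda$, and
$\partial(1,\lambda,\lambda,1)=(a,0,0,0,-a)$. The diagonal $(\chi_i\chi_{i+1}/2)_i$ is
admissible there, because either it is unramified or $s=b=0$. Comparing it with $c$ by
\eqref{adj} gives $(c_1-c_5)\cup a=0$. So $x\cup a=(sb-2f)\cup a$ at $v$. This is zero for
$v\neq\q$, where both factors are unramified. At $\q$ it is $-2f\cup a\neq0$. This
contradicts reciprocity.

\smallskip
$\bullet$ Let $p=3$ and $\zeta_9\notin K$. Take $b$ trivial above $3$ and ramified at a
prime $\q_0\nmid3$ inert in $K(\zeta_9)$. Let $S$ consist of the places above $3\infty$ and
those where $b$ ramifies. Since $b\cup b=0$, Lemma~\ref{char} gives a character $a$ which
equals $b$ at $\q_0$, is trivial on the rest of $S$, and is ramified at one more prime,
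where $b$ is trivial. Then $\theta:=(b,a,a,a,b)\in C_5$.

Take $e=(1,0,-1)$. Where $a=0$, the system \eqref{sys} has the solution $(0,0,-1)$.
Elsewhere $b=\lambda a$, and it has the solution $(1,\lambda,0)$. By \eqref{five},
$$\pm R(e)=\sum_{a|_{\Gamma_v}\neq0}\inv_v(\omega\cup b)=\inv_{\q_0}(\omega\cup b)\neq0 .
\eqno\qedhere$$
\end{proof}

\emph{For the rest of the paper $p=2$.} Write a character $\tilde a$ with values in $\Z/4$
in binary digits as $a+2\gamma_a$. Then $d\gamma_a=a\cup a$ and
$d(a\gamma_a)=a\cup\gamma_a+\gamma_a\cup a$. Part $(i)$ of the next proposition is a variant
of the examples in \cite{GMT} and \cite{MS}, and it completes the proof of
Theorem~\ref{range}.

\begin{prop}\label{words}
\begin{enumerate}
\item[$(i)$] For $\tilde a,\tilde s$ as in Lemma~\ref{pair}, we have
$(a,a,s,a+s)\in C_4\smallsetminus D_4^3$.
\item[$(ii)$] Let $\tilde a,\tilde s,\q$ satisfy Lemma~\ref{pair}$(i)$, let
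$h\in H^1(\ga)$, and let $v_0$ be a place where $\tilde s=0$. Suppose that at each
$v\neq v_0,\q$, either $\tilde s=0$ and $h=0$, or $a=s=0$, or $v$ is finite and
$\tilde a,\tilde s,h$ are unramified. Then every admissible diagonal on $\ga$ satisfies:
\begin{align*}
\inv_{v_0}(c_2\cup a)&\neq0&&\text{if }\theta=(h+a,\,a,\,s,\,a+s,\,h),\\
\inv_{v_0}(c_1\cup a)&\neq0&&\text{if }\theta=(h,\,s,\,a,\,a,\,h+a+s,\,s).
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
$\bullet$ Let $c$ be admissible for $(h+a,a,s,a+s,h)$. The cochain
$$\Omega:=c_2\cup(a+s)+a\cup(\gamma_s+as)+\gamma_a\cup s$$
is a cocycle on $\ga$. We compute its local classes.

$-$ Where $\tilde s=0$, it is $c_2\cup a$. If also $h=0$, this vanishes because $\kappa_1$
does.

$-$ Where $a=0$, it is $\kappa_2+\gamma_a\cup s\equiv\gamma_a\cup s$. This is nonzero at
$\q$, and zero if $s=0$.

$-$ Suppose that $\tilde a,\tilde s,h$ are unramified and $a\neq0$. If $s=a$, then $\Omega$
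is unramified and its class is zero. If $s=0$, its class is $c_2\cup a$. This vanishes by
$\kappa_1$ if $h=0$, and by $\kappa_2$ and $\kappa_3$ if $h=a$.

$-$ Where $\tilde s=\tilde a$, we have $\Omega=d(\gamma_a+a\gamma_a)$.

Reciprocity now gives the first assertion of $(ii)$. In $(i)$, the classes $a\cup a$,
$s\cup s$ and $a\cup s$ are locally trivial everywhere, so the tuple is in $C_4$. If it had
a $3$-lift, the computation with $h=0$ would produce a class with exactly one nonzero
invariant.

\smallskip
$\bullet$ Let $c$ be admissible for $(h,s,a,a,h+a+s,s)$. Then
$x:=c_1+c_2+c_5+as+\gamma_s$ and $x':=c_3+\gamma_a$ are characters of $\ga$. Put
$\Omega:=x\cup a+x'\cup s$.

$-$ Where $\tilde s=0$, its class is $c_1\cup a$, by $\kappa_2$ and $\kappa_4$. If also
$h=0$, this vanishes by $\kappa_1$.

$-$ Where $a=0$, its class is $\gamma_a\cup s$, by $\kappa_2$.

$-$ Suppose that $\tilde a,\tilde s,h$ are unramified and $a\neq0$. Write $s=\lambda a$ and
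$h=\lambda'a$. Then $(a,a,s,0,a)=\partial(1,1+\lambda',\lambda,1)$. So by \eqref{adj}, the
class of $\Omega$ is unchanged if we replace $c$ by the diagonal of an unramified plan.
Hence it is zero.

Reciprocity gives the second assertion of $(ii)$.
\end{proof}

\subsection{Subfields of $\Q_2$}

The two tuples above each force a link at $v_0$. We overlap them so that the two links are
at distance three.

\begin{prop}\label{ten}
If $K$ embeds in $\Q_2$, then $D_{10}^3\neq D_{10}^4$ for $\ga$.
\end{prop}

\begin{proof}
Let $K_{v_0}=\Q_2$, and let $S$ be the set of places above $2$, $5$ and $\infty$. Let
$\tilde a,\tilde a'$ be the restrictions to $\ga$ of quartic Dirichlet characters of
conductors $16$ and $5$. Thus $a$ and $a'$ are the Kummer characters of $2$ and $5$. The
last part of Lemma~\ref{pair}, applied first to $\tilde a$ and $S$ and then to $\tilde a'$
and $S\cup\{\q\}$, gives $(\tilde s,\q)$ and $(\tilde s',\q')$.

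The Hilbert symbols $(-1,2)$ and $(-1,5)$ are trivial over $\Q_2$. So Lemma~\ref{char} gives
a character $h$ which is the class of $-1$ at $v_0$, is trivial on the rest of
$S\cup\{\q,\q'\}$, and is ramified at one more prime, where $a,s,a',s'$ are trivial. The
five characters $a,s,a',s',h$ are independent. Put
$$\theta:=(h+a,\ a,\ s,\ a+s,\ h,\ s',\ a',\ a',\ h+a'+s',\ s').$$
All consecutive cup products are locally trivial, so $\theta\in C_{10}$. In terms of square
classes, the restriction of $\theta$ to $v_0$ is $(-2,2,1,2,-1,1,5,5,-5,1)$.

Let $e\in\El$. By Lemma~\ref{system}$(ii)$, $e_i=0$ for $i\notin\{2,5,8\}$. At $v_0$, the
two characters in each of the equations $i=2,3,5,6$ of \eqref{sys} are independent. This
gives $e_2=t_2=0$ and $e_5=t_5=0$. Then $P_8=0$ gives $e_8=0$. So $\El=0$, and
$\theta\in D_{10}^3$ by Theorem~\ref{crit}.

Now apply Proposition~\ref{words}$(ii)$ to the first five and to the last six entries of
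$\theta$. It shows that every admissible diagonal on $\ga$ has links $3$ and $6$ at $v_0$.
By Lemma~\ref{bad}, $\theta\notin D_{10}^4$.
\end{proof}

\begin{exem}
Over $\Q$, the hypotheses of Proposition~\ref{words}$(ii)$ hold for both pairs if
$\tilde s,\tilde s'$ have conductors $73$ and $1609$ and $h$ is the class of $311$. Indeed
$73\equiv9\pmod{16}$ and $1609\equiv4\pmod5$. Also $2$ is a fourth power modulo $73$, both
$2$ and $5$ are fourth powers modulo $1609$, and $311\equiv-1\pmod8$ is a square modulo $5$,
$73$ and $1609$. So the tuple of square classes
$$(622,\ 2,\ 73,\ 146,\ 311,\ 1609,\ 5,\ 5,\ 5\cdot311\cdot1609,\ 1609)$$
has a $3$-lift but no $4$-lift.
\end{exem}

Finally we show that ten is the least possible length. We suppose that no $\chi_i$ is zero,
fix a place $v$ with $K_v=\Q_2$, and denote restriction to $\Gamma_v$ by a bar. Since
$d_v=3$, the cup product does not vanish identically on any plane of $H^1(\Gamma_v)$. By
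\eqref{zero}, at a link $k$ we have
\begin{equation}\label{neq}
\bar\chi_{k-2}\neq\bar\chi_{k+1},\qquad\bar\chi_{k-1}\neq\bar\chi_{k+2}.
\end{equation}
Call an index $i$ \emph{free} if $\chi_i,\chi_{i+1},\chi_{i+2}$ are independent on $\ga$.
Equivalently, $m_i$ has degree $3$ as a Boolean function. Reversing the order of $\theta$
corresponds to the inverse transpose about the antidiagonal of $U$. It preserves lifts and
links, and it preserves \eqref{sys} if we reverse $e$ and replace $t$ by the reverse of
$e-t$. So each statement below has a mirror image.

\begin{lemm}\label{long}
Suppose that $i$ is free and that $i+1$ is a link of some admissible diagonal at $v$. Let
$e\in\Ec$ satisfy $e_i=1$ and $P_i\neq0$. Then $P_i=m_i$,
$\chi_{i+3}\in\{\chi_{i+1},\chi_{i+2}\}$ and $n\geq i+5$.
\end{lemm}

\begin{proof}
By Lemma~\ref{system}$(iii)$ and $(iv)$, we have $P_i=m_i$, and $\chi_{i+3}$ is one of
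$\chi_i,\chi_{i+1},\chi_{i+2}$ or is their sum. It is not $\chi_i$, by \eqref{neq}. Suppose
that it is the sum. Then Lemma~\ref{system}$(ii)$ and \eqref{neq} force
$\bar\chi_{i-1}=\bar\chi_i\neq\bar\chi_{i+2}$. The cup product then vanishes on the plane
$\langle\bar\chi_i,\bar\chi_{i+2}\rangle$, which is impossible.

Since $P_i$ has degree $3$ and $P_{n-2}=0$, there is a free $j>i$ with $e_j=1$. We have just
seen that $j\neq i+1$. If $n\leq i+4$, then $j=i+2=n-2$ and $\chi_{j+1}=\chi_{j-1}$. This
contradicts Lemma~\ref{system}$(ii)$.
\end{proof}

\begin{prop}\label{nine}
If $n\leq9$, then $A_n=D_n^3$ for $\ga$.
\end{prop}

\begin{proof}
Let $c$ be admissible on $\ga$. We look for diagonals $c_v$ as in Corollary~\ref{good}.
Suppose that $k$ and $k+3$ are links of $c$ at a place $v$ with $K_v=\Q_2$. If the map
$$\pi:\Ec\to\F_2^2,\qquad e\mapsto(e_{k-1},e_{k+2})$$
is not onto, then by \eqref{erase} we can erase one or both links without changing the
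pairing with $\Ec$. If this holds for all such $v$ and $k$, we are done. So we fix $v$ and
$k$ for which $\pi$ is onto, and write
$(\bar\chi_{k-1},\dots,\bar\chi_{k+4})=(a,0,b,w,0,s)$.

\smallskip
$\bullet$ \emph{The indices $k-1$ and $k+2$ are free.} Suppose that $k-1$ is not. Then
$a=b$, and $w\neq a$ by \eqref{neq}. Lemma~\ref{system}$(ii)$ gives $\chi_{k-2}\neq0$, so
$k\geq3$. As $a\perp a$ and $a\perp w$, we have $w\not\perp w$. Hence $w\neq s$ and $k+2$ is
free. Take $e\in\Ec$ with $e_{k+2}=1$. Since $b\notin\{w,0\}$, the mirror image of
Lemma~\ref{long} gives $P_{k+1}=0$. So $P_{k+2}\neq0$, and $n\geq k+7\geq10$, a
contradiction. The other index is treated symmetrically.

\smallskip
$\bullet$ \emph{The shape of $\theta$.} We claim that $P_{k-2}(e)$ and $P_{k+2}(e)$ cannot
both vanish for all $e\in\Ec$. If they did, take $e$ with $\pi(e)=(1,0)$. Then
$P_{k-1}=m_{k-1}$, and Lemma~\ref{long} gives $\chi_{k+2}=\chi_{k+1}$. So $k$ and $k+1$ are
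not free, and $P_{k+2}$ has degree $3$. This proves the claim.

By symmetry we may assume that the linear map $e\mapsto P_{k+2}(e)$ is nonzero. It is then
nonzero at some $e'$ with $e'_{k+2}=1$. Lemma~\ref{long} gives $n\geq k+7$, so $k=2$ and
$n=9$. Applied with $i=1$, it gives $\chi_4=\chi_3$. Thus $b\perp b$, and $s\not\perp s$
because $s\neq b$. Applied with $i=4$, it now gives $\chi_7=\chi_5$. So
$$\theta=(\chi_1,\chi_2,B,B,X,Y,X,T,Q),$$
where $B,X,Y$ are independent and restrict to $b,0,s$.

Let $\delta_i$ be the standard basis of $\F_2^7$. If $e\in\Ec$ and $e_7=1$, then $Q=Y$ by
Lemma~\ref{system}$(ii)$, and so $\delta_6+\delta_7\in\Eg$. If $e_2m_2+e_3m_3=0$, then
$e_2\chi_2=e_3X$, and so $e_2\delta_2+e_3\delta_3\in\Eg$. Now $P_4(e')=m_4$, so $P_3(e')=0$,
and $e'_1=0$ by degree. Modulo $\Eg$ we may thus assume that $e'$ is supported on
$\{4,5,6\}$. Then $P_7(e')=0$ reads $XY(B+e_5'+e_6'T)=0$. This forces $e'_6=1$ and
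$T\in B+\langle X,Y\rangle$. Lemma~\ref{system}$(ii)$ gives $\bar Q\in\{s,\bar T\}$, and
then $\bar T\perp\bar Q$ excludes $\bar T=b+s$. Therefore
$$T=B+\epsilon X,\qquad e'=\delta_4+\epsilon\delta_5+\delta_6\qquad(\epsilon\in\F_2),$$
and the zeros of $\theta$ at $v$ are $2$, $5$ and $7$.

Moreover $\ker\pi\subset\Eg$. Indeed, let $e_1=e_4=0$; we may assume that $e_7=0$. In
$P_7(e)=0$, the degree gives $e_6=0$ and restriction to $\ker B$ gives $e_5=0$. What remains
is $e_2m_2+e_3m_3=0$. So by \eqref{sol}, every sum of forms $[c_{v'}-c,\,\cdot\,]_{v'}$ on
$\Ec$, with the $c_{v'}$ admissible, is a combination of $e_1$ and $e_4$.

\smallskip
$\bullet$ \emph{Suppose that some $e\in\Ec$ is insoluble at a place $v'\neq v$.} Every
admissible diagonal at $v'$ is an affine combination of good ones, namely those obtained by
erasing all its links or all but one. So by \eqref{sol} we can choose good diagonals on
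$S_0\smallsetminus\{v\}$ whose total contribution is a nonzero form. This form is $e_1$,
$e_4$ or $e_1+e_4$. We cancel it by erasing the link $2$, the link $5$, or both at $v$. The
result is good, and we are done.

\smallskip
$\bullet$ \emph{Suppose that every $e\in\Ec$ is soluble at every $v'\neq v$.} The places
$v'\neq v$ then contribute nothing. Put $f:=(BX)\cup Y+X\cup(BY)+(XY)\cup T$. Then
$df=\sum e_i'\hat m_i$, so $\Omega:=\sum e'_i\,c_i\cup\chi_{i+2}+f$ is a cocycle on $\ga$.

At $v'\neq v$, by \eqref{homot}, $\Omega$ is cohomologous to $\Phi:=f+\sum t_i\eta_i$. This
is a cocycle on the elementary abelian group $\theta(\Gamma_{v'})$, so its class is given by
the quadratic form $\Phi(\sigma,\sigma)=(BXY+\epsilon XY)(\sigma)$. In particular $B,X,Y$
are dependent at $v'$, and $BXY$ is there either zero or a product of two of them. The class
is thus a combination of $B\cup X$, $X\cup Y$ and $B\cup Y$. These vanish, the last one by
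Lemma~\ref{system}$(v)$.

By reciprocity, $\Omega$ is trivial at $v$ too, where it equals $c_4\cup Y+c_6\cup T$. Hence
erasing $5$ and $7$ at $v$ contributes a form which kills $e'$. This form is $0$ or $e_1$.
In the second case we erase $2$ as well. The resulting diagonal is good and contributes $0$,
so Corollary~\ref{good} applies.
\end{proof}

\end{document}
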